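\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newenvironment{stat}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title{Steiner Systems of Singly Exponential Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A design attaining Noda's bound for the number of blocks is called a $\beta(i)$ design. It is now known that each of them is a Steiner system or the complement of one, so it remains to decide which Steiner systems exist. By a theorem of Keevash, the divisibility conditions suffice for an $S(t,k,v)$ when $v$ is large in terms of $k$. We prove that they suffice as soon as $v\ge 2^{k^C}$, where $C$ is an absolute constant, for every $t<k$. This is far below the doubly exponential range in which the semi-random method works when $t$ is near $k/2$. The main tool is a block spreading construction whose group size is exponential in a power of $k$ rather than in $\binom kt$.
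\end{abstract}

\section{Introduction}

A \emph{design} on a set of $v$ points is a family of $k$-subsets, called \emph{blocks}. We write $b$ for the number of blocks. The design has \emph{parameter} $(v,k,d)$ if $d$ is the largest size of the intersection of two blocks. It is a \emph{Steiner system} $S(t,k,v)$ if each $t$-set lies in exactly one block. The starting point of Bannai and Noda \cite{BN} is the following.

\begin{stat}{Proposition 0 (Noda \cite{No})}
A design with parameter $(v,k,d)$ satisfies
\begin{equation}\label{noda}
b\sum_{j=0}^{i-1}\binom{k}{d+2i-1-j}\binom{v-k}{j}\le\binom{v}{d+2i-1}
\end{equation}
for $1\le i\le k-d$. If equality holds and $i\ge2$, then $v\le (d+2i-2)(k-d)/(i-1)$.
\end{stat}

A design with equality in \eqref{noda} is a \emph{$\beta(i)$ design}. The $\beta(1)$ designs are the systems $S(d+1,k,v)$. Bannai and Noda asked which other $\beta(i)$ designs there are. Their question contains Delsarte's conjecture on perfect codes in the Johnson scheme, which was proved by Etzion, Zhang and Zhong \cite{EZZ}. Wang, Li and Shi \cite{WLS} then showed that only Steiner systems and their complements occur. Thus the problem of equality in \eqref{noda} has become the existence problem for Steiner systems.

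An $S(t,k,v)$ can exist only if
\begin{equation}\label{div}
\binom{k-i}{t-i}\ \text{ divides }\ \binom{v-i}{t-i}\qquad(0\le i<t).
\end{equation}
These conditions are sufficient for large $v$. This is due to Wilson \cite{W2} for $t=2$ and to Keevash \cite{K1} in general, and there are further proofs in \cite{GKLO,DP,K3}. The proofs for general $t$ treat $k$ as a constant. They use semi-random packing or sparse random hypergraphs, and as far as we know they all need $\log v$ to be at least of order $\binom kt/k$. For $t$ near $k/2$ this makes $v$ doubly exponential in $k$. In the case $k=t+1$, Cui, Feng, Liu, Xu, Yu and Zhao \cite{Cui} recently constructed systems of certain special orders, one of which is below $3^{9t+15}$. We prove a singly exponential bound for all $t$, all $k$ and all admissible orders.

\begin{stat}{Theorem 1}
There is an absolute constant $C$ with the following property. If $1\le t<k$ and $v\ge2^{k^C}$, then an $S(t,k,v)$ exists if and only if \eqref{div} holds.
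\end{stat}

\noindent{\bf Remark.} For fixed $k$ and admissible $v\to\infty$, the number of systems $S(t,k,v)$ is $\big((1+o(1))\binom{v-t}{k-t}e^{1-\binom kt}\big)^b$, see \cite{K2}. If $t=\lfloor k/2\rfloor$ and $v$ is near $2^{k^C}$, then $\binom{v-t}{k-t}e^{1-\binom kt}$ tends to $0$ as $k$ grows. So Theorem 1 gives Steiner systems in a range where this count predicts none. We have not tried to optimize $C$.

\medskip
In \S2 we deduce Theorem 1 from a decomposition theorem for nearly complete hypergraphs (Theorem 2). In \S3 we return to \eqref{noda} (Theorem 3). These results rest on two basic propositions, for which we need some notation.

A \emph{$t$-graph} is a set of $t$-sets, called \emph{edges}, and $K_\lambda^{(t)}$ is the complete one on $[\lambda]=\{1,\dots,\lambda\}$. A \emph{decomposition} of a $t$-graph is a family of $k$-sets whose $t$-subsets are the edges, each occurring once. We also call $k$-sets \emph{cliques}. A \emph{signed $t$-graph} is an integer function $J$ on $t$-sets. We put
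\[
J(S)=\sum_{e\supseteq S}J(e),\qquad |J|(S)=\sum_{e\supseteq S}|J(e)|,\qquad \|J\|=\max_{|T|=t-1}|J|(T).
\]
For an integer function $\Phi$ on cliques we define $\|\Phi\|$ in the same way, and we put $\partial\Phi(e)=\sum_{Q\supseteq e}\Phi(Q)$. We call $J$ \emph{divisible} if $\binom{k-|S|}{t-|S|}$ divides $J(S)$ whenever $|S|<t$. Every $\partial\Phi$ is divisible. The \emph{link} of $J$ at $S$ is the function $Z\mapsto J(S\cup Z)$ on the $(t-|S|)$-sets disjoint from $S$. If $J$ is divisible, its link is divisible for the parameters $(t-|S|,k-|S|)$.

A \emph{complex} is a nonempty family $\cK$ closed under taking subsets. A point $x$ is \emph{exceptional} for $S\in\cK$ if $S\cup\{x\}\notin\cK$. When the points are split into \emph{groups} of size $g$, a set is \emph{transversal} if it meets each group at most once, and its \emph{type} is the set of groups it meets. A \emph{box} consists of all transversal $t$-sets of one type. For a $t$-graph $H$, we obtain $H(g)$ by replacing each vertex by a group and each edge by a box.

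Throughout, $K$ is an integer exceeding a large absolute constant $K_0$, and
\[
\Lambda=2K^3,\qquad \varepsilon=2^{-K^2},\qquad\gamma=\frac1{8K},\qquad v\ge 2^{K^{C_0}},
\]
where $C_0$ is a large absolute constant.

\begin{stat}{Proposition 4}
There is an integer $g=g(K)\le2^{K^{14}}$ such that, for all $1\le t<k\le K$, the $t$-graph $H(g)$ has a decomposition in each of the following cases.
\begin{enumerate}
\item $H=K_k^{(t)}$. Here any one transversal $k$-set may be prescribed as a block.
\item $H$ is $K_\lambda^{(t)}$, or $K_\lambda^{(t)}$ with one edge removed, where $2K^2\le\lambda\le\Lambda$.
\end{enumerate}
\end{stat}

\begin{stat}{Proposition 5}
Let $1\le t<k\le K$, and take $n$ groups of size $g=g(K)$, where $v/2\le ng\le v$. Let $\cG$ be a complex of transversal sets of size at most $k$ which contains all transversal $(t-1)$-sets. Suppose that each member of size less than $k$ has at most $v^{1-3\gamma}$ exceptional points. If the $t$-graph $\cG^{(t)}$ of $t$-sets in $\cG$ is divisible, then it has a decomposition into members of $\cG$.
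\end{stat}

Their proofs are postponed to \S4 and \S5, and \S6 lists some open problems.

Several ideas come from elsewhere. Proposition 4 is a form of Wilson's block spreading, extended to higher strength by Blanchard \cite{Bl}; see also Moh\'acsy \cite{Mo}. The usual construction spends a separate coordinate on each $t$-subset of a block. Ours spends one on each vertex, by means of the telescoping product with which Kilian \cite{Ki} randomized branching programs. The splitting and elimination of signed cliques in \S5.3, and the exchange gadgets used for it, are Keevash's \cite{K1,K3}. Covering links one after another, as in \S2, is in the spirit of the cover down step of \cite{GKLO}. Our overall scheme differs from these proofs in two ways. The approximate packing comes from hyperplanes instead of a nibble. Also, no absorber is set aside in advance, because Proposition 4(2) lets each piece of the packing give up a box afterwards.

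We write $x\lesssim y$ if $x\le(2\log_2v)^{K^c}y$ for an absolute constant $c$ not depending on $C_0$. Thus $g\lesssim1$, and a product of $K$ factors that are uniformly $\lesssim1$ is again $\lesssim1$. Since $C_0$ is large, each quantity $\lesssim1$ below is at most $v^{1/K^3}$. We use McDiarmid's bounded differences inequality and the following two results.

\smallskip
\noindent\emph{Chernoff's bound.} If $0\le X_i\le a$ and always $\sum_i\mathbb E(X_i\mid X_1,\dots,X_{i-1})\le\mu$, then $\Pr(\sum X_i\ge2\mu)\le e^{-\mu/3a}$. The same holds for any filtration to which the $X_i$ are adapted.

\smallskip
\noindent\emph{The integral design theorem} (Graver and Jurkat \cite{GJ}, Wilson \cite{W1}). On a set of at least $k+t$ points, every divisible signed $t$-graph equals $\partial\Phi$ for some integer function $\Phi$ on cliques.

\section{A bound on $v$}

\begin{stat}{Theorem 2}
Let $1\le t<k\le K$. Let $G$ be a divisible $t$-graph on $v\ge2^{K^{C_0}}$ points in which each $(t-1)$-set lies in at most $\sqrt v$ non-edges. Then $G$ has a decomposition.
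\end{stat}

Theorem 1 follows by taking $G$ complete and $K=\max(k,K_0+1)$.

\begin{proof}[Proof of Theorem 2]
Split the points into groups of size $g$ and fewer than $g$ spare points. The \emph{core} of a set $S$ consists of its spare points and of those points that share a group with another point of $S$. Call $F$ a \emph{core} if it is its own core. We go through the cores of size at most $t$ in order of nonincreasing size, ending with $\emptyset$. At stage $F$ we cover the remaining edges with core $F$ by blocks with core $F$. No edge will be covered twice, and no non-edge will be covered.

For $|S|\le t$, let $d(S)$ count the blocks chosen so far that contain $S$ and whose core is not contained in $S$. Put $\tau_i=v^{(t-i)(1-4\gamma)}$, and call $S$ \emph{saturated} if $d(S)\ge\tau_{|S|}$. At the start of stage $F$, consider the transversal sets $Z$ of size at most $k-|F|$ in the groups missing $F$. Let $\cG_F$ consist of those $Z$ for which $F\cup Z$ contains
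\begin{itemize}
\item[(a)] no saturated set $S$ with $|F\cup S|>t$, and
\item[(b)] no non-edge and no edge already covered.
\end{itemize}
The blocks of this stage will have the form $F\cup Z$ with $Z\in\cG_F$.

We first show that this rule maintains
\begin{equation}\label{load}
d(S)\lesssim\tau_{|S|}\qquad(|S|<t).
\end{equation}
A stage $F$ with $|F\cup S|>t$ adds at most one block through $S$, and adds none once $S$ is saturated. These stages contribute at most $\tau_{|S|}+1$. A stage $F\not\subseteq S$ with $|F\cup S|\le t$ adds at most $v^{t-|F\cup S|}$ blocks through $S$. There are $\lesssim v^{a-1}$ cores with $|F\setminus S|=a\ge1$, since the last point of $F\setminus S$ must be spare or share a group with another point of $F$. So these stages contribute $\lesssim v^{t-|S|-1}\le\tau_{|S|}$. This proves \eqref{load}. As $\sum_{x\notin S}d(S\cup\{x\})\le Kd(S)$, each $S$ with $|S|<t$ has $\lesssim v^{1-4\gamma}$ saturated one-point extensions.

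Suppose that a $t$-subset $S$ of $F\cup Z$ is covered by an earlier block, with core $F'$. The core of $S$ lies in $F$, whereas $F'\not\subseteq F$. Hence $F'\not\subseteq S$, and $S$ is saturated because $\tau_t=1$. It follows that each member of $\cG_F$ of size less than $k-|F|$ has $\lesssim v^{1-4\gamma}+\sqrt v$ exceptional points, which is at most $v^{1-3\gamma}$.

If $|F|=t$, there is nothing to do unless $F$ is an uncovered edge. In that case $\emptyset\in\cG_F$, and we find a block by adding one point at a time.

Let $|F|<t$. The uncovered part of $G$ is divisible, so its link at $F$ is divisible. The edges through $F$ with a larger core have been covered, so this link consists exactly of the $(t-|F|)$-sets in $\cG_F$. All smaller transversal sets belong to $\cG_F$. Proposition 5, with parameters $(t-|F|,k-|F|)$, decomposes the link into sets $Z\in\cG_F$. The blocks $F\cup Z$ pairwise share fewer than $t$ points, and by (b) they contain only uncovered edges. This completes stage $F$. After the last stage every edge is covered.
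\end{proof}

\section{Application to $\beta(i)$ designs}

\begin{stat}{Theorem 3}
Let $0\le d\le k-2$, $t=d+1$ and $v\ge2^{k^C}+k!$.
\begin{enumerate}
\item A $\beta(i)$ design with parameter $(v,k,d)$ exists if and only if $i=1$ and \eqref{div} holds.
\item Whether or not \eqref{div} holds, some design with parameter $(v,k,d)$ has
\[
b\ge\Big(1-\frac{k\cdot k!}{v-k}\Big)\binom vt\Big/\binom kt .
\]
\end{enumerate}
\end{stat}

\begin{proof}
(1) For $i\ge2$, Proposition 0 gives $v\le k^2$. For $i=1$ apply Theorem 1. Each $d$-set lies in $(v-d)/(k-d)>1$ blocks of the system, so the parameter is $(v,k,d)$.

(2) Choose $v'$ with $v-k!<v'\le v$ and $v'\equiv t-1\pmod{k!}$. Then $(k-i)\cdots(k-t+1)$ divides $v'-t+1$, so $v'$ satisfies \eqref{div}. Take an $S(t,k,v')$, and note that $\binom{v'}t\ge(1-k!/(v-k))^t\binom vt$.
\end{proof}

\section{Proof of Proposition 4}

We first find a fractional decomposition and then lift it. Put $s=k-t$.

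\begin{lem}\label{decoder}
Let $\lambda\ge k+t$ and let $e\subseteq[\lambda]$ be a $t$-set. There is a rational function $u$ on the $k$-subsets $B$ of $[\lambda]$, depending only on $|B\cap e|$, such that $\partial u=\binom{\lambda-t}s\mathbf 1_e$ and $u(B)=1$ for $B\supseteq e$. Moreover $(\lambda!)^tu$ is integral and $|u|\le2^{\lambda t}$. If $\lambda\ge2K^2$, then $|u|\le1$.
\end{lem}

\begin{proof}
Write $u_i$ for the value when $|B\cap e|=i$, and put $u_t=1$. The equation at a $t$-set meeting $e$ in $j<t$ points is
\[
\sum_{i\ge j}\binom{t-j}{i-j}\binom{\lambda-2t+j}{s-i+j}u_i=0 .
\]
The coefficient of $u_j$ is $a_j=\binom{\lambda-2t+j}s$, a positive divisor of $\lambda!$. The coefficients sum to $a=\binom{\lambda-t}s\le2^\lambda$. So we can solve successively for $u_{t-1},\dots,u_0$, and $|u_j|\le(a/a_j-1)\max_{i>j}|u_i|$. If $\lambda\ge2K^2$, then $a/a_j\le(1+t/K^2)^s<2$.
\end{proof}

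Let $\Gamma$ be a nontrivial finite group acting transitively, on the right, on a set $X$. Let $H$ be a $t$-graph on $[\Lambda]$, possibly with isolated vertices. A \emph{labelled block} consists of a $k$-set $B$ all of whose $t$-subsets are edges, a point $x\in X$, and elements $a_y\in\Gamma$ for $y\in B$. Its \emph{output} at an edge $Y=\{y_1<\dots<y_t\}\subseteq B$ is $xa_Y$, where $a_Y=a_{y_1}\cdots a_{y_t}$. The next lemma is the key step of the paper.

\begin{lem}\label{spread}
Suppose we have a list of labelled blocks such that, for each edge $Y$, every point of $X$ is the output at $Y$ of exactly one labelled block containing $Y$. Then $H(g)$ has a decomposition for $g=|\Gamma|^{\Lambda^2}$.
\end{lem}

\begin{proof}
Put $\Sigma=\Gamma^\Lambda$. The number $|\Sigma|$ is a product of prime powers, each at least $2^\Lambda$. A product of Reed--Solomon codes therefore gives a set $\cM$ of functions $[\Lambda]\to\Sigma$ such that any values prescribed at $t$ places are taken by exactly one member of $\cM$. We identify each group of $H(g)$ with $\Sigma^\Lambda$.

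An element $f=(f_1,\dots,f_\Lambda)$ of $\cM^\Lambda$ specifies the point $(f_1(y),\dots,f_\Lambda(y))$ in group $y$. For any $t$-set $Y$, this gives a bijection from $\cM^\Lambda$ to the box of type $Y$. Let $r_y(f)\in\Gamma$ be the first entry of $f_y(y)$, and put
\[
R_y(f)=r_y(f)\,r_{y+1}(f)\cdots r_\Lambda(f),\qquad R_{\Lambda+1}(f)=1 .
\]
Fix $x_0\in X$. Given a labelled block $(B,x,(a_y))$ and $f\in\cM^\Lambda$, we form a clique $Q(f)$ of type $B$ as follows. For each $y\in B$, take the point specified by $f$ in group $y$ and replace its entry $r_y=R_yR_{y+1}^{-1}$ by
\[
r_y'=R_ya_yR_{y+1}^{-1}=r_y\,R_{y+1}a_yR_{y+1}^{-1}.
\]
We keep the cliques $Q(f)$ with $x_0R_1(f)=x$, and we claim that the cliques kept for all labelled blocks form a decomposition.

Let $Y\subseteq B$ be an edge, and let $\tilde f\in\cM^\Lambda$ specify the $t$-subset of $Q(f)$ of type $Y$. If $y\in Y$, then $r_y(\tilde f)=r_y'$. If $y\notin Y$, then $f_y$ was not altered at any place in $Y$, so $\tilde f_y=f_y$ and $r_y(\tilde f)=r_y$. From $\tilde f$ we can therefore recover $r_\Lambda,r_{\Lambda-1},\dots,r_1$ in turn, undo the replacements, and recover $f$. Hence $f\mapsto\tilde f$ is a permutation of $\cM^\Lambda$. The product of the $r_y(\tilde f)$ telescopes:
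\[
R_1(\tilde f)=R_1(f)\,a_Y .
\]
So the edge of type $Y$ specified by $\tilde f$ lies in one kept clique of this labelled block if $x_0R_1(\tilde f)=xa_Y$, and in none otherwise. The left side depends only on the edge. By hypothesis exactly one labelled block has this output.
\end{proof}

\begin{proof}[Proof of Proposition 4]
Put $D=(\Lambda!)^K$ and $X=\mathbb Z_{K^2}\times\mathbb Z_D$. Let $\Gamma$ be the group of all permutations $(c,h)\mapsto(c+a,\,h+\chi(c))$ of $X$, where $a\in\mathbb Z_{K^2}$ and $\chi:\mathbb Z_{K^2}\to\mathbb Z_D$ is any function. It is transitive of order $K^2D^{K^2}$, so $g=|\Gamma|^{\Lambda^2}\le2^{K^{14}}$.

(1) Restrict the members of $\cM^\Lambda$ to $k$ groups. Permuting the points within the groups makes any given transversal a block.

(2) Fix a $t$-set $e$, taking the missing edge if there is one. Put $w(B)=D/\binom{\lambda-t}s$ if $H$ is complete, and $w(B)=D(1-u(B))/\binom{\lambda-t}s$ otherwise. By Lemma \ref{decoder}, $w(B)$ is a nonnegative integer depending only on $|B\cap e|$. It vanishes if $B$ contains a non-edge, and $\sum_{B\supseteq Y}w(B)=D$ for each edge $Y$.

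Write $B'\prec B$ if the largest element of the symmetric difference lies in $B$. This is a linear order. For an edge $Y\subseteq B$ let
\[
\sigma(B,Y)=\sum_{B'\prec B,\ B'\supseteq Y}w(B').
\]
For fixed $Y$, the numbers $\sigma(B,Y)+h$ with $B\supseteq Y$ and $0\le h<w(B)$ run once through $0,\dots,D-1$. We show that $\sigma(B,Y)$ can be computed by a product in $\Gamma$.

Put $m_z=K$ for $z\in e$ and $m_z=1$ otherwise, and let $\kappa_y=\sum_{z\in Y,\,z<y}m_z$. Then $\kappa_y<K^2$, and $\kappa_y$ determines how many points of $Y$ below $y$ lie inside $e$ and how many lie outside. Fix $B$, and sort the sets $B'$ in the sum by the largest element $y\in B\setminus Y$ of the symmetric difference. Such a $B'$ agrees with $B$ above $y$ and omits $y$. Below $y$ it is any set of the right size containing $Y\cap[y-1]$. The total weight of these sets depends only on $y$ and $\kappa_y$. Thus
\[
\sigma(B,Y)=\sum_{y\in B\setminus Y}\psi_y(\kappa_y)
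\]
for functions $\psi_y$ on $\mathbb Z_{K^2}$ that do not depend on $Y$. Put $F_z=\sum_{y\in B,\,y\ge z}\psi_y$. Summing $F_{z+1}(\kappa_{z+1})-F_z(\kappa_z)$ over $z\in[\lambda]$ gives
\[
\sigma(B,Y)=F_1(0)+\sum_{z\in Y}\chi_z(\kappa_z),\qquad \chi_z(\kappa)=F_{z+1}(\kappa+m_z)-F_z(\kappa).
\]
For each $B$, each $c_0\in\mathbb Z_{K^2}$ and each $h_0$ with $0\le h_0<w(B)$, take the labelled block with
\[
x=(c_0,\ h_0+F_1(0)),\qquad a_z:(c,h)\mapsto(c+m_z,\ h+\chi_z(c-c_0)).
\]
Its output at $Y$ is $(c_0+\sum_{z\in Y}m_z,\ h_0+\sigma(B,Y))$. These outputs run once through $X$, so Lemma \ref{spread} applies.
\end{proof}

\section{Proof of Proposition 5}

In this section $t,k,n$ are as in Proposition 5. In particular $n\le v\lesssim n$.

\subsection{Packings of the set of groups}

Here the ground set has $n$ elements. A \emph{packing} is a family of subsets, called \emph{pieces}, of sizes between $2K^2$ and $\Lambda$, any two of which share fewer than $t$ elements. A $t$-set is \emph{missed} if it lies in no piece. A complex is \emph{rich} if each member of size less than $\Lambda$ has at most $n^{1-2\gamma}$ exceptional elements.

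\begin{lem}\label{perm}
Let $\cP$ be a packing, $\cK$ a rich complex, and $\pi$ a uniformly random permutation of the ground set. Let $T$ be a $(t-1)$-set, and let $A_1,\dots,A_N$ be disjoint nonempty sets outside $T$ with $T\cup A_i\in\cK$ and $|T\cup A_i|\le\Lambda$. Call $i$ \emph{bad} if some piece of $\pi\cP$ not belonging to $\cK$ has at least $t$ elements in $T\cup A_i$. With probability at least $1-n^{-2K}$, at most $n^{1-\gamma/2}$ indices are bad.
\end{lem}

\begin{proof}
Let $W$ be the number of bad indices and $m=32K^2$. Then $\mathbb E(W/n)^m$ is the probability that $m$ independent uniform elements of $[n]$ are all bad indices. Reveal $\pi^{-1}$ on $T$, and draw these elements in turn. For each drawn $i\le N$ carry out the following steps, stopping at the first mishap. Only $\lesssim1$ values of $\pi$ are ever revealed.

First, it is a mishap if $\pi^{-1}$ has already been revealed at an element of $A_i$. This has conditional probability $\lesssim1/n$.

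Next, reveal $\pi^{-1}(x)$ for $x\in A_i$ one at a time. It is a mishap if this value falls in a piece of $\cP$ that already contains $t$ revealed preimages. There are $\lesssim1$ such pieces, so the probability is $\lesssim1/n$.

If there has been no mishap, each piece of $\pi\cP$ with at least $t$ elements in $T\cup A_i$ has exactly $t$ revealed elements, and these form a member of $\cK$. Reveal the other elements of these $\lesssim1$ pieces one at a time. It is a mishap if the revealed part of one of them leaves $\cK$. Since $\cK$ is rich, the probability is $\lesssim n^{-2\gamma}$.

A bad index always causes a mishap. Hence $\mathbb E(W/n)^m\le n^{-\gamma m}$, and Markov's inequality gives $\Pr(W>n^{1-\gamma/2})\le n^{-\gamma m/2}=n^{-2K}$.
\end{proof}

\begin{lem}\label{pack}
Let $\cH$ be a rich complex containing all $(t-1)$-sets. There is a packing by members of $\cH$ in which each $(t-1)$-set lies in at most $\varepsilon n$ missed $t$-sets.
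\end{lem}

\begin{proof}
\emph{Step 1: most $(t-1)$-sets.} Choose a prime $q$ with $n/K^3\le q\le2n/K^3$, and give the elements independent uniform labels in $\mathbb F_q^{t+1}$. For each linear hyperplane, take the set of elements with labels in it, provided its size lies in $[2K^2,\Lambda]$ and any $t$ of its labels are linearly independent. These sets form a packing $\cP_0$.

Call a set of size at most $t-1$ \emph{good} if its labels are linearly independent and their span contains the label of no other element. Let $\cK_0$ consist of the sets all of whose subsets of size at most $t-1$ are good. Every piece belongs to $\cK_0$. The empty set fails to be good with probability $\lesssim1/n$.

Fix $T$ with $|T|\le t-2$, and condition on linearly independent labels for $T$. The quotient by their span has dimension at least $3$. Count the elements $x\notin T$ whose label in the quotient is zero, or spans the same line as the label of another element. The count has mean $\lesssim1$, and changing one label changes it by at most $4$. By McDiarmid's inequality it is, with high probability, at most $n^{2/3}$ for all $T$. If $T$ is good and $x$ is not counted, then $T\cup\{x\}$ is good. So each member of $\cK_0$ of size less than $\Lambda$ has $\lesssim n^{2/3}$ exceptional elements. Hence $\cK_0$ is rich, and the proportion of $(t-1)$-sets outside it is $\lesssim n^{-1/3}$.

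Now fix a $(t-1)$-set $T$, and condition on its labels and on its being good. The other labels are independent and uniform outside the span of the labels of $T$. For $x\notin T$, the hyperplane spanned by $T\cup\{x\}$ contains $t+\mathrm{Bin}(n-t,\frac1{q+1})$ elements. The binomial mean lies between $K^3/3$ and $K^3$, so this number is outside $[2K^2,\Lambda]$ with probability $e^{-\Omega(K^3)}\le\varepsilon/8$. Given that it is inside, some $t$ of the labels are dependent with probability $\lesssim1/q$. So the expected number of missed $t$-sets through $T$ is at most $\varepsilon n/4$. Changing one label affects two hyperplanes through $T$, and changes this number by at most $2\Lambda$. By McDiarmid's inequality we can fix the labels so that, in addition, each $(t-1)$-set of $\cK_0$ lies in at most $\varepsilon n/2$ missed $t$-sets.

\emph{Step 2: all $(t-1)$-sets.} We maintain a packing $\cP$ contained in a rich complex $\cK$, starting with $(\cP_0,\cK_0)$. Take a random permutation $\pi$. Insert all pieces of $\pi\cP_0$ that are not in $\cK$, and delete the old pieces that share $t$ elements with an inserted one. Replace $\cK$ by the rich complex $\cK\cup\pi\cK_0$.

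For a $(t-1)$-set $T\in\pi\cK_0\setminus\cK$, all pieces of $\pi\cP_0$ through $T$ are inserted. So $T$ lies in at most $\varepsilon n/2$ missed sets. For $T\in\cK$, apply Lemma \ref{perm} to $\cP_0$, taking the $T\cup A_i$ to be the old pieces through $T$. With high probability, no such $T$ gains more than $\Lambda n^{1-\gamma/2}$ missed sets. By Markov's inequality, with probability at least $1/2$ the number of $(t-1)$-sets outside the complex is multiplied by at most $n^{-1/4}$. Choose $\pi$ with both properties. After $4K$ repetitions all $(t-1)$-sets are in the complex, and each lies in at most $2\varepsilon n/3$ missed sets.

\emph{Step 3.} Permute this packing at random and delete the pieces outside $\cH$. Apply Lemma \ref{perm} for each $T$, taking the $A_i$ to be the singletons $\{x\}$ with $T\cup\{x\}\in\cH$. With high probability the deletion creates at most $n^{1-\gamma/2}+n^{1-2\gamma}\le\varepsilon n/3$ missed sets through any $T$.
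\end{proof}

\subsection{Sparse integral decompositions}

In this subsection all signed graphs and all functions on cliques are supported on transversal sets. Two signed $t$-graphs are \emph{congruent} if their difference is divisible. If $\Psi$ is a function on $(k-|S|)$-sets, $S*\Psi$ is obtained by adding $S$ to each of them.

\begin{lem}\label{partite}
A divisible signed $t$-graph $J$ on at least $k+t$ groups equals $\partial\Phi$ for some $\Phi$ on the same groups.
\end{lem}

\begin{proof}
Choose a representative in each group, and write $\bar x$ for that of the group of $x$. Regard sets as monomials, and substitute $x=\bar x+(x-\bar x)$. We get
\[
J=\sum_S\prod_{x\in S}(x-\bar x)\,J_S ,
\]
where $S$ runs over transversal sets of non-representatives, and $J_S$ is the link at $S$ with each point replaced by its representative. Each degree of $J_S$ is a sum of degrees of the link, so $J_S$ is divisible. By the integral design theorem, $J_S=\partial\Phi_S$ on the representatives of the groups missing $S$. (For $|S|=t$ this is trivial.) Put $\Phi=\sum_S\prod_{x\in S}(x-\bar x)\Phi_S$. In $\partial\Phi$, the terms omitting both $x$ and $\bar x$ for some $x\in S$ cancel, and what remains is $J$.
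\end{proof}

\begin{lem}\label{gen}
For each set $U$ of at least $t$ groups, every signed $t$-graph on $U$ is congruent to a signed $t$-graph $z$ on $U$ with $\|z\|\lesssim1$.
\end{lem}

\begin{proof}
The congruence classes form a subgroup $A$ of $\bigoplus_{|S|<t}\mathbb Z/\binom{k-|S|}{t-|S|}\mathbb Z$. Its exponent divides $K!$, and $|A|\le2^\ell$ for a positive integer $\ell\lesssim|U|^{t-1}$. Draw independent uniform edges. Let $p_i$ be the probability that the class of the $i$th edge is not generated by the earlier ones. The $p_i$ are nonincreasing and have sum at most $\ell$, so $p_{2\ell+1}\le1/2$.

The symmetries of the grouped set are transitive on edges. Hence each fixed edge is generated by $2\ell$ random edges with probability at least $1/2$. So $2\ell\lceil t\log_2v+2\rceil$ random edges generate $A$ with probability at least $3/4$. A random edge contains a given $(t-1)$-set with probability $\lesssim|U|^{1-t}$. By Chernoff's bound we may also assume that each $(t-1)$-set lies in $\lesssim1$ of the drawn edges. Take for $z$ a combination of them with coefficients in $[0,K!)$.
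\end{proof}

\begin{lem}\label{split}
Let a set $U$ of groups be partitioned into $U_0,\dots,U_{\rho-1}$, where $\rho\lesssim1$ and $|U_0|\ge2K$. For $I\subseteq[\rho-1]$ with $|I|\le t$, put $U_I^+=U_0\cup\bigcup_{i\in I}U_i$. Every divisible $J$ on $U$ is a sum of divisible signed graphs $J_I$ on $U_I^+$ such that $\sum_I|J_I|\le|J|+E$ on every edge, where $E\ge0$ and $\|E\|\lesssim1$.
\end{lem}

\begin{proof}
The \emph{pattern} of a set of points is the set of $i\ge1$ such that it meets a group of $U_i$. We treat the sets $I$ in order of nonincreasing size. We keep a divisible remainder $R$, initially $J$, which has no edges of the patterns already treated.

Let $I\ne\emptyset$, and let $R_I$ be the restriction of $R$ to edges of pattern $I$. If $S$ has pattern $I$, then $R_I(S)=R(S)$, so $R_I$ satisfies the divisibility condition at $S$. We claim that $R_I$ is congruent to a signed graph on $U_I^+$ with no edge of pattern $I$. Go through the sets $S$ of pattern $I$ that avoid the groups of $U_0$, in order of nonincreasing size. When $S$ is reached, the current link at $S$ is supported on $U_0$ and is divisible. By Lemma \ref{partite} it equals $\partial\Psi$ with $\Psi$ on $U_0$. Subtract $\partial(S*\Psi)$. This removes the edges through $S$ and preserves the congruence class. The other edges it changes have their part outside $U_0$ properly contained in $S$. The claim follows.

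Each edge now left lies on $U^+_{I\setminus\{i\}}$ for some $i\in I$. Applying Lemma \ref{gen} to these sets, we find $z_I$ on $U_I^+$, congruent to $R_I$, with no edge of pattern $I$ and with $\|z_I\|\lesssim1$. Put $J_I=R_I-z_I$ and replace $R$ by $R-J_I$. At the end put $J_\emptyset=R$. We may take $E=2\sum_I|z_I|$, a sum of at most $\rho^t\lesssim1$ terms.
\end{proof}

\begin{lem}\label{integral}
If $L$ is a divisible $t$-graph with $\|L\|\le v^{1-\gamma}$, then $L=\partial\Phi$ for some $\Phi$ with $\|\Phi\|\le v^{1-\gamma/2}$.
\end{lem}

\begin{proof}
\emph{Step 1: cutting $L$ into small divisible parts.} Put $\rho=2^{K^4}$, and let $h$ be the largest integer with $\rho^h\le n^{1-\gamma}$. Then $h\lesssim1$ and $(2K^K)^h\le n^{\gamma/4}$. We build a tree of depth $h$. Each node carries a set $U$ of groups and a divisible signed graph on $U$, and the root carries all the groups and $L$. At each node, give the groups independent uniform labels in $\{0,\dots,\rho-1\}$, and apply Lemma \ref{split} to obtain the children $(U_I^+,J_I)$. There are at most $n^t$ nodes on each level.

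We choose the labels level by level so that two properties hold. First, each label class at a node $U$ has size between $|U|/2\rho$ and $2|U|/\rho$. Then every node has at least $n/(2\rho)^h\ge n^{\gamma/2}$ groups, so this property holds at the next level with high probability. Each leaf has at most $n(2K/\rho)^h\le n^{2\gamma}$ groups.

Secondly, each set of $t-1$ groups lies in at most
\[
c_\ell=\rho^t(\log_2v)^2(2K^K\rho)^\ell
\]
nodes of level $\ell$. A node containing the set has at most $\rho^t$ children, and on average at most $\rho^t((t+1)/\rho)^{t-1}\le K^K\rho$ of them contain the set. So this property also passes to the next level with high probability, by Chernoff's bound.

Now $L$ is the sum of the signed graphs $P$ at the leaves. Since $c_\ell\lesssim n^{1-3\gamma/4}$, Lemma \ref{split} gives
\begin{equation}\label{leaves}
\Big\|\sum_P|P|\Big\|\lesssim v^{1-3\gamma/4}.
\end{equation}
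The entries grow by $\lesssim1$ on each level. So each leaf has $|P|(\emptyset)\lesssim n^{2\gamma t}\le v^{1/4}$.

\emph{Step 2: a linear bound on $2K$ points.} Let $J\ne0$ be divisible on a transversal set of $2K$ points, for any parameters $t<k\le K$. We claim that $J=\partial\Psi$ with $\sum|\Psi|\lesssim\sum|J|$. This is trivial for $t=0$. Otherwise Lemma \ref{decoder} gives a positive integer $M\lesssim1$ such that each $M\mathbf 1_e$ equals $\partial\Psi_e$ with $\sum|\Psi_e|\lesssim1$. Take any solution from the integral design theorem, and reduce its entries modulo $M$ to get $\Psi_0$. Then $J-\partial\Psi_0$ is a multiple of $M$. Expressing it through the $\Psi_e$ proves the claim.

\emph{Step 3: decomposing the leaves.} For each leaf $P$ choose independently a uniform transversal $2K$-set $A_P$ in the groups outside that leaf. Start with $R=P$, and let $i$ run through $t,t-1,\dots,0$. At stage $i$, every edge of $R$ has at most $i$ points outside $A_P$. So the link of $R$ at an $i$-set $S$ disjoint from $A_P$ is a divisible signed graph on $A_P$. Write it as $\partial\Psi_S$ by Step 2, and subtract all the $\partial(S*\Psi_S)$ from $R$.

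For any $S'$ disjoint from $A_P$, the cliques through $S'$ used at this stage have total absolute weight $\lesssim|R|(S')$. Hence $|R|(S')$ grows by a factor $\lesssim1$. After $t+1$ stages we have $P=\partial\Phi_P$. For a $(t-1)$-set $T$, the absolute weight of $\Phi_P$ on cliques through $T$ is
\[
\lesssim\sum_{S\subseteq T}|P|(S)\,\mathbf 1[T\setminus S\subseteq A_P].
\]
For different $P$ these sums are independent, and each is $\lesssim v^{1/4}$. The indicator has mean $\lesssim v^{-(t-1-|S|)}$, while \eqref{leaves} gives $\sum_P|P|(S)\lesssim v^{t-1-|S|}v^{1-3\gamma/4}$. So the total mean is $\lesssim v^{1-3\gamma/4}$. By Chernoff's bound, $\Phi=\sum_P\Phi_P$ satisfies $\|\Phi\|\le v^{1-\gamma/2}$ with high probability.
\end{proof}

\subsection{Removing the negative cliques}

Let $\cG^*\subseteq\cG$ consist of the sets $Z$ such that every transversal set of the same type as $Z$ is in $\cG$. It is a complex containing all transversal $(t-1)$-sets. Each of its members of size less than $k$ has $\lesssim v^{1-3\gamma}$ exceptional points. Let $\cH$ consist of the sets of groups all of whose subsets of size at most $k$ are types of members of $\cG^*$. Then $\cH$ is rich. Fix a packing $\cP\subseteq\cH$ given by Lemma \ref{pack}.

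A \emph{gadget} consists of a transversal set of at most $2K$ points, called its \emph{root}, and a family of at most $4(2K)^K$ cliques on the root and some abstract \emph{new} vertices. Each clique must meet the root in at most $t$ points. A \emph{fresh edge} is a $t$-subset of one of the cliques that is not contained in the root. There are at most $K^{2K}$ of them. Once the new vertices have been placed at actual points, a fresh edge \emph{uses} the piece that contains its type. Put $\omega=K^{10K}$.

\begin{lem}\label{embed}
Let $\theta\in\{\varepsilon,\varepsilon^2\}$. Suppose that each set of $t-1$ groups lies in at most $2\omega\varepsilon n$ pieces that are already used. Take a list of gadgets such that, for each set of $i\le t-1$ groups, at most $\theta n^{t-i}$ gadgets have a fresh edge meeting the root in a set of that type. Then the new vertices can be placed so that the following hold.
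\begin{itemize}
\item[(a)] The vertices of each gadget lie in distinct groups.
\item[(b)] A subset of a clique of a gadget is in $\cG$ if its intersection with the root is in $\cG$. The same holds for $\cG^*$.
\item[(c)] Every fresh edge uses a piece. These pieces are distinct and were not used before.
\item[(d)] Each set of $t-1$ groups lies in at most $\omega\theta n$ newly used pieces.
\end{itemize}
\end{lem}

\begin{proof}
Treat the gadgets in turn, and stop if (d) fails after one of them. Place each new vertex $w$ uniformly among the points $x$ that obey the following rules.
\begin{enumerate}
\item The group of $x$ contains no placed vertex of this gadget, and lies in no piece containing the groups of $t$ placed vertices of this gadget. (The root counts as placed.)
\item For each set $Z$ of placed vertices lying in a clique with $w$, if $Z\in\cG$ then $Z\cup\{x\}\in\cG$. The same holds for $\cG^*$.
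\item For each such $Z$ of size $t-1$, the type of $Z\cup\{x\}$ lies in a piece that was unused when this gadget was started.
\end{enumerate}
The first two rules exclude $\lesssim v^{1-3\gamma}$ points. The third excludes at most $K^{2K}(\varepsilon+3\Lambda\omega\varepsilon)n\le n/4$ groups. So at least half of all points are available, and $w$ falls in any given group with conditional probability at most $2/n$.

The rules give (a) and (b). If two fresh edges of one gadget used the same piece, the last vertex placed in their union would break rule 1. Together with rule 3 this gives (c).

Fix a set of $t-1$ groups. The pieces through it contain at most $n\Lambda^t$ sets of $t$ groups. Consider one of these, and a fresh edge that meets its root in $i$ points. Given the earlier gadgets, the edge gets this type with probability at most $t!(2/n)^{t-i}$. This can happen only if its $i$ root points lie in these $t$ groups. So the conditional expectations of the numbers of pieces through the fixed set used by the successive gadgets sum to at most
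\[
n\Lambda^t\cdot2^t\cdot\theta K^{2K}\cdot t!\,2^t\le\omega\theta n/2 .
\]
Each gadget contributes at most $K^{2K}$. By Chernoff's bound and a union bound, with high probability (d) never fails.
\end{proof}

We need two exchange gadgets. Choose a prime $p$ with $k\le p\le2k$, and consider the complete $k$-partite $t$-graph on $[k]\times\mathbb F_p$. It has a decomposition $\Upsilon^+$ into the graphs of the polynomials of degree less than $t$. It has another, $\Upsilon^-$, into the graphs of the monic polynomials of degree $t$. Two different cliques of $\Upsilon^+\cup\Upsilon^-$ share at most $t$ vertices. The \emph{splitting gadget} has a clique $Q\in\Upsilon^+$ as its root, and consists of all the other cliques.

Next take two copies $\Upsilon_1^\pm$ and $\Upsilon_2^\pm$. Identify a clique of $\Upsilon_1^-$ with a clique of $\Upsilon_2^+$, calling it $Q^0$, and keep all other vertices distinct. The union of the two $t$-graphs has the decompositions
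\[
\Xi^+=\Upsilon_1^+\cup(\Upsilon_2^+\setminus\{Q^0\}),\qquad\Xi^-=(\Upsilon_1^-\setminus\{Q^0\})\cup\Upsilon_2^- .
\]
Fix an edge $e\subseteq Q^0$, and let $Q^+\in\Upsilon_1^+$ and $Q^-\in\Upsilon_2^-$ be the cliques containing it. Then $Q^+\cap Q^-=e$. Every other clique of $\Xi^\pm$ meets $Q^+\cup Q^-$ in at most $t$ vertices. This intersection lies inside $Q^+$ or inside $Q^-$, and differs from $e$. The \emph{elimination gadget} has root $Q^+\cup Q^-$ and consists of these other cliques.

\begin{proof}[Proof of Proposition 5]
We apply Lemma \ref{embed} three times.

\emph{Round 1: missed boxes.} From each box in $\cG^*$ whose type is missed by $\cP$, choose one edge. Make it the root of a gadget consisting of a single clique through it. Lemma \ref{embed} applies with $\theta=\varepsilon$, and gives a family $\cQ^0\subseteq\cG^*$ of cliques.

For each $Q\in\cQ^0$, decompose the union of the boxes of the edges of $Q$ by Proposition 4(1). These unions are disjoint and cover all missed boxes in $\cG^*$. They take at most one box from each piece. Proposition 4(2) decomposes the remaining boxes of each piece. Hence $\cG^{*(t)}$ has a decomposition, and
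\[
L=\cG^{(t)}\setminus\cG^{*(t)}
\]
is divisible. Since $\|L\|\lesssim v^{1-3\gamma}$, Lemma \ref{integral} gives $L=\partial\Phi$ with $\|\Phi\|\le v^{1-\gamma/2}$. Write $\Phi$ as a list of transversal cliques with signs $\pm1$, allowing repetitions.

\emph{Round 2: splitting.} Attach a splitting gadget to each entry $Q$ of the list. By the bound on $\|\Phi\|$, Lemma \ref{embed} applies with $\theta=\varepsilon^2$. Replace $Q$ by the cliques of $\Upsilon^-$, with the sign of $Q$, and those of $\Upsilon^+\setminus\{Q\}$, with the opposite sign. The boundary of the list is still $L$. Each fresh edge lies in exactly one positive and one negative clique of its gadget.

Call a clique of the new list \emph{near} if it meets the root of its gadget in $t$ points, and call that $t$-set its \emph{base}. All its other edges are fresh. The cliques that are not near have only fresh edges, and belong to $\cG^*$ by (b). Each edge of $Q$ is the base of exactly one near clique of the gadget of $Q$, and this clique has the sign of $Q$. So for every $t$-set $e$, the signs of the near cliques with base $e$ sum to $L(e)\in\{0,1\}$. Arrange these cliques in pairs of opposite sign. For each $e\in L$ one positive clique is left over, and it belongs to $\cG$ by (b).

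\emph{Round 3: elimination.} Let $(Q^+,Q^-)$ be a pair with base $e$. Suppose that $w\in Q^+\setminus e$ and $w'\in Q^-\setminus e$ lay in the same group. Replacing one point of $e$ by $w$ and by $w'$ would give two fresh edges of the same type, contrary to (c). So $Q^+\cap Q^-=e$ and $Q^+\cup Q^-$ is transversal. Attach an elimination gadget to each pair.

Any set of $i\le t-1$ points in a near clique lies in a fresh edge of that clique. Different near cliques have different fresh edges. By (c) and (d) for Round 2, at most $\omega\varepsilon^2n^{t-i}\le\varepsilon n^{t-i}$ near cliques contain an $i$-set of a given type. So Lemma \ref{embed} applies with $\theta=\varepsilon$.

Replace each pair by the cliques of $\Xi^-\setminus\{Q^-\}$, taken positive, and those of $\Xi^+\setminus\{Q^+\}$, taken negative. None of these contains $e$. Each other edge of $Q^+$ lies in exactly one of them, which is positive. Each other edge of $Q^-$ lies in exactly one of them, which is negative. Each fresh edge of this round lies in one of each sign. Each of these cliques meets the root in a subset of a near clique that does not contain the base. That subset is in $\cG^*$ by (b) for Round 2. So the clique is in $\cG^*$ by (b) for Round 3.

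\emph{Conclusion.} Let $A$ be the set of fresh edges of Rounds 2 and 3. Let $\cQ^+$ and $\cQ^-$ be the final families of positive and negative cliques. We have shown that $\cQ^-\subseteq\cG^*$ is a decomposition of $A$, and that $\cQ^+\subseteq\cG$ is a decomposition of the disjoint union $A\cup L$.

For each $Q\in\cQ^0\cup\cQ^-$, use Proposition 4(1) to decompose the union of the boxes of the edges of $Q$, with $Q$ itself as a block. By (c), the fresh edges of all three rounds use distinct pieces. So these unions are disjoint, cover the missed boxes in $\cG^*$, and take at most one box from each piece. Decompose what remains of each piece by Proposition 4(2). Since $\cP\subseteq\cH$, we obtain a decomposition of $\cG^{*(t)}$ into members of $\cG^*$ which contains $\cQ^-$. Replacing $\cQ^-$ by $\cQ^+$ gives a decomposition of $\cG^{(t)}$ into members of $\cG$.
\end{proof}

\section{Some open problems}

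Theorem 1 leaves a gap between $2^{k^C}$ and the necessary condition $v\ge(t+1)(k-t+1)$ for a system with $t<k<v$.

\begin{stat}{Problem 1}
Let $v_0(k)$ be the least number such that \eqref{div} is sufficient for all $t<k$ and all $v\ge v_0(k)$. Is $\log v_0(k)=k^{o(1)}$, or is $\log v_0(k)\ge k^c$ for some $c>0$ and all large $k$?
\end{stat}

Our exchange gadgets have exponentially many cliques in $t$, so the present method does not reach orders subexponential in $t$.

\begin{stat}{Problem 2}
Are there systems $S(t,t+1,v)$ with $t+1<v\le2^{o(t)}$?
\end{stat}

The extreme case is the family $S(t,t+1,2t+2)$ appearing in \cite{BN}, whose members are both $\beta(1)$ and $\beta(2)$ designs. Our results say nothing about it.

\begin{stat}{Problem 3}
Is there an $S(t,t+1,2t+2)$ with $t>5$?
\end{stat}

\begin{thebibliography}{99}
\bibitem{BN} Etsuko Bannai and R. Noda, Some bounds for the number of blocks III, \emph{Discrete Math.} 339 (2016).
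\bibitem{Bl} J. L. Blanchard, A construction for orthogonal arrays with strength $t\ge3$, \emph{Discrete Math.} 137 (1995).
\bibitem{Cui} F. Cui, T. Feng, H. Liu, L. Xu, S. Yu and B. Zhao, Deterministic polynomial-time constructions of Steiner systems $S(t,t+1,v)$, arXiv:2612.48332.
\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.
\bibitem{EZZ} T. Etzion, X. Zhang and W. Zhong, There are no nontrivial perfect codes in the Johnson scheme, arXiv:2609.23128.
\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023).
\bibitem{GJ} J. E. Graver and W. B. Jurkat, The module structure of integral designs, \emph{J. Combin. Theory Ser. A} 15 (1973).
\bibitem{K1} P. Keevash, The existence of designs, arXiv:1401.3665.
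\bibitem{K2} P. Keevash, Counting designs, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem{K3} P. Keevash, A short proof of the existence of designs, arXiv:2411.18291.
\bibitem{Ki} J. Kilian, Founding cryptography on oblivious transfer, \emph{Proc. 20th ACM Symposium on Theory of Computing} (1988).
\bibitem{Mo} H. Moh\'acsy, The asymptotic existence of group divisible designs of large order with index one, \emph{J. Combin. Theory Ser. A} 118 (2011).
\bibitem{No} R. Noda, Some bounds for the number of blocks, \emph{European J. Combin.} 22 (2001), 91--94.
\bibitem{WLS} X. Wang, S. Li and M. Shi, A complete classification of diameter-perfect codes in Johnson space, arXiv:2612.48149.
\bibitem{W1} R. M. Wilson, The necessary conditions for $t$-designs are sufficient for something, \emph{Utilitas Math.} 4 (1973).
\bibitem{W2} R. M. Wilson, An existence theory for pairwise balanced designs III, \emph{J. Combin. Theory Ser. A} 18 (1975).
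\end{thebibliography}
\end{document}
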